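# Shalom's spectral gap conjecture and the unitary dual of a higher rank lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be an irreducible lattice in a product $G$ of at least two noncompact simple groups over local fields of characteristic zero. We prove that every unitary representation of $\Gamma$ is the direct sum of a representation that extends continuously to $G$ and a representation with a uniform spectral gap. This proves Shalom's spectral gap conjecture. It follows that $\Gamma$ is weak identity excluding and has property $(\tau)$, and that Connes' character rigidity conjecture holds in characteristic zero. We also obtain a strong spectral gap that is uniform over all irreducible lattices of $G$, congruence or not. No factor is assumed to have property (T).

## 1. Introduction

Throughout, $G=G_1\times\dots\times G_r$ with $r\ge2$. Each $G_i$ is one of the following:

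- a connected noncompact simple Lie group with finite centre;
- a central quotient of $\mathbf G_i(k_i)$, where $k_i$ is a $p$-adic field and $\mathbf G_i$ is simply connected, absolutely almost simple and isotropic.

We fix a lattice $\Gamma<G$ that is *irreducible*: its projection to every proper subproduct is dense. Examples are $\mathrm{SL}_2(\mathbb Z[\sqrt2])$, $\mathrm{SL}_2(\mathbb Z[1/p])$, and the cocompact quaternionic lattices in $\mathrm{SL}_2(\mathbb R)^2$. Hilbert spaces are separable.

### The problem

Marrakchi [Ma] calls a group *weak identity excluding* (WIE) if its only irreducible unitary representation with almost invariant vectors is the trivial one. He proves that this holds exactly when every affine isometric action with almost fixed points is evanescent. He asks whether a finitely generated WIE group must be virtually nilpotent or have property (T). This is true for amenable groups [Ja]. Products such as $\mathbb Z\times\mathrm{SL}_3(\mathbb Z)$ are formal counterexamples, so the real question is whether the property has any source other than nilpotence and (T).

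The group $G$ is WIE, which makes $\Gamma$ a natural candidate. One then has to show that almost invariant vectors for $\Gamma$ always come from $G$. This is a well-known open problem.

> **Shalom's spectral gap conjecture** (see [BS2, §1 and Conjecture 105]). If no nonzero subrepresentation of a unitary representation $\pi$ of $\Gamma$ extends continuously to $G$, then $\pi$ does not have almost invariant vectors.

As Bader and Sauer explain in [BS2], it implies Lubotzky's property $(\tau)$ conjecture and Connes' character rigidity conjecture.

### Previous results

If some $G_i$ has property (T), the conjecture follows from methods of Margulis [Mar, Ch. III] and Lubotzky–Zimmer [LZ]. Without such a factor, the best results I know are the following.

- **Cohomology.** Shalom [Sh] proved superrigidity for *reduced* first cohomology. Bader–Sauer [BS1] computed unitary cohomology below the rank for Lie groups $G$, assuming that $G$ has (T) or that the representation already extends to $G$.
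- **Stabilizers.** Bader–Gelander–Levit [BGL] proved a spectral gap for certain Koopman representations with large stabilizers. Machado–Yifrach [MY] recently proved the Stuck–Zimmer conjecture for lattices in real Lie groups. This settles character rigidity for the characters $\gamma\mapsto m(\mathrm{Fix}\,\gamma)$ of probability preserving actions.
- **Characters.** Character rigidity was known in the presence of a factor with (T) [Be2, Pe, BBHP], and for non-uniform lattices [PT, DGGHL].
- **Finite covers.** Congruence lattices have a uniform strong spectral gap [Cl]. For cocompact irreducible lattices in $\mathrm{PSL}_2(\mathbb R)^d$, the congruence subgroup property is unknown. There, Kelmer–Sarnak [KS] obtained the integrability exponent $6+\epsilon$ with finitely many exceptions depending on the lattice. Kelmer [Ke] obtained uniformity over the congruence covers of a fixed lattice.

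### New results

**Theorem A.** *There are a finite set $S\subset\Gamma$ and $\varepsilon>0$ such that every unitary representation $(\pi,H)$ of $\Gamma$ splits into subrepresentations $H=H_c\oplus H_0$ with the following properties.*

1. *$\pi|_{H_c}$ extends to a continuous unitary representation $\sigma$ of $G$, and $\sigma(G)''=\sigma(\Gamma)''$.*
2. *$\max_{s\in S}\|\pi(s)\xi-\xi\|\ge\varepsilon\|\xi\|$ for every $\xi\in H_0$.*

*In particular, Shalom's conjecture holds.*

**Theorem B.** *Restriction is a homeomorphism from an open neighbourhood of the trivial representation in $\widehat G$ onto an open neighbourhood of the trivial representation in $\widehat\Gamma$. The group $\Gamma$ is WIE.*

Thus $\mathrm{PSL}_2(\mathbb Z[\sqrt2])$ is WIE, although it is nonamenable, just infinite and has the Haagerup property. By the main theorem of [Ma], every affine isometric action of $\Gamma$ with almost fixed points is evanescent, and decompositions into irreducible and evanescent parts are unique.

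**Theorem C.**

1. *Suppose $\pi(\Gamma)''$ is a finite von Neumann algebra, or $\pi$ is a permutation representation. Then the inequality in Theorem A(2) holds for all $\xi\perp H^\Gamma$. In particular, $\Gamma$ has properties $(\tau)$ and (T;FD), and every co-amenable subgroup of $\Gamma$ has finite index.*
2. *If $G$ has trivial centre, every extremal character of $\Gamma$ is either $\delta_e$ or the normalized trace of a finite-dimensional irreducible representation.*
3. *If $G$ is a real Lie group, every action of $\Gamma$ on a CAT(0) cube complex, of any dimension, has bounded orbits.*

Statement (3) is property FW, conjectured for these lattices by Cornulier [Co]. See [CFI] for finite-dimensional complexes and [Zh] for recent related work.

For a probability measure $\mu$ and a representation on a space $U$, write $\|\mu\|_U$ for the norm of $\int g\,d\mu(g)$ on $U$.

**Theorem D.** *Let $\pi$ be a finite-dimensional unitary representation of $\Gamma$ without invariant vectors. For every symmetric probability measure $\mu$ on a factor $G_i$,*
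$$\|\mu\|_{\operatorname{Ind}_\Gamma^G\pi}\le\|\mu\|_{L^2_0(G/\Gamma)}^{1/2}.$$
*Consequently, each $G_i$ has a spectral gap on $L^2_0(G/\Gamma)$ that is uniform over all irreducible lattices $\Gamma<G$. For $G=\mathrm{PSL}_2(\mathbb R)^d$, each partial Laplacian on $L^2_0(\Gamma\backslash(\mathbb H^2)^d)$ is at least $\frac{25}{128}\cdot\frac{103}{128}>0.157$.*

The last bound corresponds to the exponent $128/25<6$, with no exceptions.

**Theorem E.** *The natural map $H^q(G,H_c)\to H^q(\Gamma,H)$ is an isomorphism for $q=1$. In particular, every affine isometric action of $\Gamma$ on a Hilbert space has a nonempty closed invariant affine subspace on which it extends continuously to $G$. If $\Gamma$ is cocompact, the map is an isomorphism for all $q<\operatorname{rank}G$.*

The cohomology here is unreduced. For cocompact lattices, this is the unitary case of [BS2, Conjecture 8].

### Method

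View $\operatorname{Ind}_\Gamma^G\pi$ as the space of sections of a Hilbert bundle over $G/\Gamma$. We show that a section of low energy for one factor and a section of low energy for another factor have *exactly constant* pointwise inner product (Theorem 2.5). Low energy sections therefore span a trivial subbundle, and $G$ acts on its fibre.

The proof compares two exponential rates, in the spirit of Sarnak–Xue [SX]. Playing commuting groups against each other is a familiar idea from the work of Margulis, Shalom [Sh] and Popa [Po]. The new ingredient is the decoupling inequality of Lemma 2.2.

### Standard facts

Fix on each $G_i$ a symmetric probability measure $\mu_i$ with a continuous compactly supported density, positive on a generating neighbourhood of the identity.

**(F1)** (Howe–Moore [HM].) Suppose a unitary representation of $G_I=\prod_{i\in I}G_i$ has no nonzero $G_i$-invariant vector for any $i\in I$. Then its coefficients vanish at infinity. In particular, $G_i$ has no nontrivial finite-dimensional unitary representation. Its action on $G/\Gamma$ is ergodic by irreducibility, hence mixing.

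**(F2)** (Harish-Chandra, Bernstein.) $G$ is CCR, so points of $\widehat G$ are closed.

**(F3)** Every irreducible lattice in $G$ is commensurable with a congruence lattice [Mar, Ch. IX]. There is $\rho_0<1$ such that $\|\mu_i\|_{L^2_0(G/\Gamma_0)}\le\rho_0$ for all $i$ and all irreducible congruence lattices $\Gamma_0<G$.

The second part of (F3) is the theorem of Selberg, Gelbart–Jacquet, Burger–Sarnak and Clozel [Cl]; see [Le] for this uniform formulation. Congruence lattices are defined in the simply connected algebraic form, and transferred to $G$ by taking the image in $G/Z(G)$ and then the full preimage.

## 2. Decoupling

This section uses no structure theory. Let a second countable locally compact group $L$ act on a standard probability space $X$, preserving the measure. Let $V=L^2(X;H)$. For $v,w\in V$ put
$$[v,w](x)=\langle v(x),w(x)\rangle,\qquad |v|=[v,v]^{1/2},\qquad \|v\|_p=\big\||v|\big\|_{L^p(X)}.$$
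Inner products are linear in the first variable. Assume that $V$ carries a continuous unitary representation of $L$ that is *compatible* with the action on $X$:
$$g(fv)=(gf)(gv),\qquad [gv,gw]=g[v,w]\qquad(g\in L,\ f\in L^\infty(X)).$$

Let $\mu$ be a symmetric probability measure on $L$. Write $A=\int g\,d\mu(g)$, both on $V$ and on $L^2(X)$. Suppose that
$$\|A\|_{L^2_0(X)}\le\rho,\qquad \sqrt\rho<\lambda<1 .$$
Let $E\subset V$ be the spectral subspace of $A$ for $\{t:|t|\ge\lambda\}$. Then $A$ is invertible on $E$, and $\|A^{-n}|_E\|\le\lambda^{-n}$.

**Lemma 2.1.** *There is $C=C(\rho,\lambda)$ such that $\|w\|_4\le C\|w\|_2$ for all $w\in E$.*

*Proof.* Let $\|w\|_2=1$ and $k\ge0$. Write $w=A^ku$ with $\|u\|_2\le\lambda^{-k}$. Then
$$|w|\le A^k|u|\le\lambda^{-k}+r_k,\qquad\text{where } r_k=\Big|A^k|u|-\int_X|u|\Big|.$$
The spectral gap on $X$ gives $\|r_k\|_2\le(\rho/\lambda)^k$. On the set $X_k=\{2\lambda^{-k}<|w|\le2\lambda^{-k-1}\}$ we have $|w|\le2r_k$. Hence
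$$\int_{X_k}|w|^4\le4\lambda^{-2k-2}\cdot4\|r_k\|_2^2\le16\lambda^{-2}(\rho/\lambda^2)^{2k}.$$
This is summable because $\rho<\lambda^2$. The set $\{|w|\le2\}$ contributes at most $4$. ∎

The next lemma says that elements of $E$ behave almost as if they were independent of all bounded functions on $X$.

**Lemma 2.2 (decoupling).** *Let $(\Omega,\nu)$ be a probability space. Let $f_\omega\in L^\infty(X)$ and $w_\omega\in E$ be measurable families with $\|f_\omega\|_\infty\le1$ and $\|w_\omega\|_2\le1$. Put*
$$t=\int f_\omega\otimes w_\omega\,d\nu(\omega)\in L^2(X)\otimes E .$$
*Then for every $n\ge1$,*
$$\Big\|\int f_\omega w_\omega\,d\nu(\omega)\Big\|_2\le\lambda^{-n}\big(\|t\|+C\rho^{n/2}\big).$$

*Proof.* Let $u_\omega=A^{-n}w_\omega\in E$. Then
$$\int f_\omega w_\omega\,d\nu=\int_L\Big(\int f_\omega\cdot gu_\omega\,d\nu(\omega)\Big)d\mu^{*n}(g).$$
Apply Jensen's inequality in $g$, expand the square, and use $[gu,gu']=g[u,u']$. This gives
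$$\Big\|\int f_\omega w_\omega\,d\nu\Big\|_2^2\le\iint\Big(\int_X f_\omega\overline{f_{\omega'}}\;A^n[u_\omega,u_{\omega'}]\Big)d\nu(\omega)\,d\nu(\omega').\tag{2.1}$$
The function $[u_\omega,u_{\omega'}]$ has mean $\langle u_\omega,u_{\omega'}\rangle$. By Lemma 2.1, its $L^2$-norm is at most $C^2\lambda^{-2n}$. Therefore
$$\big\|A^n[u_\omega,u_{\omega'}]-\langle u_\omega,u_{\omega'}\rangle\big\|_2\le C^2\rho^n\lambda^{-2n}.$$
So the right side of (2.1) is at most
$$\iint\langle f_\omega,f_{\omega'}\rangle\langle u_\omega,u_{\omega'}\rangle\,d\nu\,d\nu+C^2\rho^n\lambda^{-2n}.$$
The double integral equals $\|(1\otimes A^{-n})t\|^2$, which is at most $\lambda^{-2n}\|t\|^2$. ∎

**Lemma 2.3.** *If $w_k\in E$ tends weakly to $0$, then $\|[w_k,v]\|_1\to0$ for every $v\in V$.*

*Proof.* Suppose not. After rescaling and passing to a subsequence, we may assume that
$$\|w_k\|_2\le1,\qquad\|[w_k,v]\|_1\ge\delta>0,\qquad|\langle w_k,w_l\rangle|\le2^{-k-l}\quad(k\ne l).$$
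Choose functions $f_k$ of modulus one with $f_k[w_k,v]=|[w_k,v]|$. The tensor $t_N=\frac1N\sum_{k=1}^N f_k\otimes w_k$ satisfies $\|t_N\|^2\le(N+1)/N^2$. By Lemma 2.2,
$$\delta\le\Big\langle\frac1N\sum_{k=1}^Nf_kw_k,\,v\Big\rangle\le\lambda^{-n}\big(\|t_N\|+C\rho^{n/2}\big)\|v\|_2 .$$
Letting $N\to\infty$ and then $n\to\infty$ gives a contradiction. ∎

**Corollary 2.4.**

(a) *If $\dim H<\infty$, then $\dim E<\infty$.*

(b) *Suppose the action of $L$ on $X$ commutes with a weakly mixing measure preserving action of a group $L'$. Then $\|\mu\|_{L^2_0(X)\otimes\sigma}\le\sqrt\rho$ for every unitary representation $\sigma$ of $L$.*

*Proof.* (a) Suppose $(w_k)$ is an infinite orthonormal sequence in $E$. Apply Lemma 2.3 to the constant sections given by a basis of $H$. It gives $\|w_k\|_1\to0$. But Hölder's inequality gives $1=\|w_k\|_2\le\|w_k\|_1^{1/3}\|w_k\|_4^{2/3}$, which contradicts Lemma 2.1.

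(b) Take $V=L^2(X)\otimes\sigma$ with the diagonal action of $L$, and let $w\in E\cap(L^2_0(X)\otimes\sigma)$. By weak mixing, there are $s_k\in L'$ tending weakly to $0$ on $L^2_0(X)$. The vectors $w_k=(s_k\otimes1)w$ lie in $E$ and tend weakly to $0$.

For a constant section $v$, we have $\|[w_k,v]\|_1=\|[w,v]\|_1$. By Lemma 2.3 this number is $0$. Hence $w=0$. Since $\lambda\in(\sqrt\rho,1)$ was arbitrary, the bound follows. ∎

**Theorem 2.5.** *Let $L_1\times L_2$ act on $X$, and compatibly on $V$, with $L_1$ weakly mixing on $X$. For $i=1,2$, let $A_i$ be the operator of a symmetric probability measure $\nu_i$ on $L_i$, and assume $\|A_i\|_{L^2_0(X)}\le\rho$. Let $\rho^{1/4}<\lambda<1$, and let $E_i\subset V$ be the spectral subspace of $A_i$ for $\{|t|\ge\lambda\}$.*

*Then $[w,v]$ is almost everywhere constant for all $w\in E_1$ and $v\in E_2$.*

*Proof.* Let $w$ and $v$ be unit vectors. Let $f$ have mean zero and $\|f\|_\infty\le1$. Then
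$$A_2^n(fw)=\int(hf)(hw)\,d\nu_2^{*n}(h).$$
Each $hw$ lies in $E_1$, because $L_2$ commutes with $A_1$. The corresponding tensor is
$$t=A_2^n(f\otimes w)\in L^2_0(X)\otimes V.$$
Corollary 2.4(b), applied to $L_2$, gives $\|t\|\le\rho^{n/2}$. Lemma 2.2, applied to $L_1$, then gives
$$\|A_2^n(fw)\|_2\le(1+C)\lambda^{-n}\rho^{n/2}.$$
Since $v\in E_2$ and $A_2$ is self-adjoint,
$$\Big|\int_Xf\,[w,v]\Big|=\big|\langle A_2^n(fw),A_2^{-n}v\rangle\big|\le(1+C)\Big(\frac{\sqrt\rho}{\lambda^2}\Big)^n\longrightarrow0 .$$
Thus $[w,v]$ integrates to zero against every bounded function of mean zero, so it is constant. ∎

## 3. Flat subspaces and finite covers

From now on $X=G/\Gamma$. Given $(\pi,H)$, let $V=\operatorname{Ind}_\Gamma^G\pi$. This is the space of measurable maps $v:G\to H$ with
$$v(x\gamma)=\pi(\gamma)^{-1}v(x),\qquad\int_X\|v\|^2<\infty,$$
on which $G$ acts by left translation. A Borel fundamental domain $D$ for $\Gamma$, of measure one, identifies $V$ with $L^2(X;H)$. The representation is compatible in the sense of §2.

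Call a closed $G$-invariant subspace $W\subset V$ *flat* if $[v,w]$ is almost everywhere constant for all $v,w\in W$. For example, $V^{G_i}$ is flat, because $G_i$ is ergodic on $X$.

**Lemma 3.1.** *If $W$ is flat, there is a $\Gamma$-equivariant linear isometry $J:W\to H$ such that each $w\in W$ satisfies*
$$w(x)=J(x^{-1}w)\quad\text{for almost every }x\in G.\tag{3.1}$$

*Proof.* The continuous elements of $W$ form a $G$-invariant subspace. It is dense because it contains $C_c(G)*W$. For such $w$, flatness and continuity give $\|w(x)\|=\|w\|_2$ for every $x$. So $w\mapsto w(e)$ extends to an isometry $J$ on $W$.

For continuous $w$ we have $J(\gamma w)=w(\gamma^{-1})=\pi(\gamma)Jw$ and $J(x^{-1}w)=w(x)$. Both identities pass to $W$ by density. ∎

**Proof of Theorem D.** Put $\rho=\|\mu\|_{L^2_0(X)}$. We may assume $\rho<1$. Fix $\lambda\in(\sqrt\rho,1)$ and $j\ne i$.

By Corollary 2.4(a), the spectral subspace $E$ is finite-dimensional. It is $G_j$-invariant, so $E\subset V^{G_j}$ by (F1). Lemma 3.1 embeds $V^{G_j}$ equivariantly in $H$. Hence $V^{G_j}$ is finite-dimensional, and $G$ acts trivially on it. Its image therefore lies in $H^\Gamma=0$. So $E=0$, which proves the inequality.

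Now let $\Gamma$ be any irreducible lattice. Choose a commensurable congruence lattice $\Gamma_0$, and put $\Gamma'=\Gamma\cap\Gamma_0$. Then
$$L^2_0(G/\Gamma)\subset L^2_0(G/\Gamma')=L^2_0(G/\Gamma_0)\oplus\operatorname{Ind}_{\Gamma_0}^G\ell^2_0(\Gamma_0/\Gamma').$$
The inequality just proved, applied to $\Gamma_0$, gives
$$\|\mu\|_{L^2_0(G/\Gamma)}\le\|\mu\|_{L^2_0(G/\Gamma_0)}^{1/2}.\tag{3.2}$$
By (F3), $\|\mu_i\|_{L^2_0(G/\Gamma)}\le\sqrt{\rho_0}$ for all $i$ and all $\Gamma$.

Finally let $G=\mathrm{PSL}_2(\mathbb R)^d$. Take for $\mu$ the bi-$\mathrm{PSO}(2)$-invariant probability measure on $G_i$ that averages over hyperbolic circles of radius $R$. For $0\le s<\frac12$, the spherical function of Laplace eigenvalue $s(1-s)$ is $\asymp_s e^{-sR}$.

The Jacquet–Langlands correspondence and the bound $7/64$ of [BB] give $s\ge\frac12-\frac7{64}=\frac{25}{64}$ in $L^2_0(G/\Gamma_0)$. Hence $\|\mu\|_{L^2_0(G/\Gamma_0)}\ll e^{-25R/64}$. Letting $R\to\infty$ in (3.2) gives $s\ge\frac{25}{128}$ in $L^2_0(G/\Gamma)$. ∎

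## 4. Proofs of Theorems A and B

For the rest of the paper, put $\rho=\sqrt{\rho_0}$ and fix $\lambda\in(\rho^{1/4},1)$. Let $A_i$ be the operator of $\mu_i$, and put $A=A_1\cdots A_r$. By Theorem D, (F1) and Corollary 2.4(b),
$$\|A_i\|_{L^2_0(X)}\le\rho,\qquad\|A_i\|_{L^2_0(X)\otimes\sigma}\le\sqrt\rho<\lambda\tag{4.1}$$
for every unitary representation $\sigma$ of $G_i$.

Call $\pi$ *gapped* if $\|A\|_{\operatorname{Ind}\pi}\le\lambda$. Direct sums of gapped representations are gapped.

**Lemma 4.1.** *There is a finite set $S\subset\Gamma$ such that every gapped $\pi$ satisfies $\max_{s\in S}\|\pi(s)\xi-\xi\|\ge\sqrt{1-\lambda}\,\|\xi\|$ for all $\xi$.*

*Proof.* Define $\kappa:G\to\Gamma$ by $x\in D\kappa(x)$. For a unit vector $\xi$, let $v_\xi(x)=\pi(\kappa(x))^{-1}\xi$. This is a unit vector of $V$.

Let $\nu$ be the law of $\kappa(g^{-1}x)^{-1}$, where $g$ has law $\mu_1\times\dots\times\mu_r$ and $x$ is independent and uniform in $D$. It does not depend on $\pi$, and
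$$\langle Av_\xi,v_\xi\rangle=\sum_\gamma\nu(\gamma)\langle\pi(\gamma)\xi,\xi\rangle.$$
Therefore $\sum_\gamma\nu(\gamma)\|\pi(\gamma)\xi-\xi\|^2\ge2(1-\lambda)$. Any finite $S$ with $\nu(\Gamma\setminus S)\le(1-\lambda)/4$ works. ∎

Let $E_i\subset V$ be the spectral subspace of $A_i$ for $\{|t|\ge\lambda\}$. Define $W$ to be the smallest closed $G$-invariant subspace containing all the spaces
$$E_i\cap E_j\quad(i\ne j)\qquad\text{and}\qquad V^{G_i}.\tag{4.2}$$
The $A_i$ are commuting self-adjoint contractions that preserve $W^\perp$. So the definition gives
$$\|A_iA_j\|_{W^\perp}\le\lambda\quad(i\ne j),\qquad(W^\perp)^{G_i}=0.\tag{4.3}$$

**Proposition 4.2.** *$W$ is flat.*

*Proof.* Let $i\ne j$, $w\in E_i$, $v\in E_j$ and $g,g'\in G$. Write $g'^{-1}g=ab$ with $a\in G_i$ and $b\in\prod_{k\ne i}G_k$. Then
$$[gw,g'v]=g'a\,[bw,a^{-1}v].$$
Here $bw\in E_i$ and $a^{-1}v\in E_j$. By Theorem 2.5, this function is constant.

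Since $V^{G_i}\subset E_i$, this handles every pair of spaces in (4.2), except when both are the same $V^{G_i}$. That space is itself flat. The claim follows because $[\cdot,\cdot]:V\times V\to L^1(X)$ is continuous and sesquilinear. ∎

**Proof of Theorem A.** Let $J:W\to H$ be given by Lemma 3.1, and put
$$H_c=JW,\qquad H_0=H_c^\perp,\qquad\sigma(g)=JgJ^{-1}.$$
Then $\sigma$ is a continuous extension of $\pi|_{H_c}$.

By (3.1), the elements of $W$ take values in $H_c$. So $\operatorname{Ind}H_0\subset W^\perp$. By (4.3), $H_0$ is gapped, and Lemma 4.1 gives (2).

The construction is functorial. A bounded $\Gamma$-map $T:H\to H'$ induces a $G$-map $\widetilde T:V\to V'$. This map intertwines the spectral projections of the $A_i$. Hence $\widetilde TW\subset W'$, and $TJ=J'\widetilde T$ on $W$. In other words,
$$T(H_c)\subset H'_c,\quad\text{and } T|_{H_c}\text{ is $G$-equivariant.}\tag{4.4}$$
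An operator on $H_c$ commuting with $\Gamma$ extends by zero to $H$. By (4.4) it commutes with $G$. So $\sigma(\Gamma)'=\sigma(G)'$, which completes (1). ∎

*Remark.* This proof works equally for real Hilbert spaces. It also proves Theorem A for any lattice in a product of at least two second countable locally compact groups, provided each factor acts on $G/\Gamma$ weakly mixingly and with a spectral gap.

**Proof of Theorem B.** Put
$$\mathcal U=\{\sigma\in\widehat G:\|A\|_\sigma>\lambda\},\qquad\mathcal U_\Gamma=\{\pi\in\widehat\Gamma:\pi\text{ is not gapped}\}.$$
Norms of convolution operators can only decrease under weak containment, and induction preserves weak containment. So both sets are open. Both contain the trivial representation.

For any unitary representation $\sigma$ of $G$,
$$\operatorname{Ind}(\sigma|_\Gamma)=\sigma\oplus\big(L^2_0(X)\otimes\sigma\big),\tag{4.5}$$
where the first summand consists of the maps $x\mapsto\sigma(x)^{-1}\xi$. By (4.1), every $E_i$ lies in the first summand, and hence so does $W$.

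*Injectivity.* If $\sigma\in\mathcal U$, then $W\ne0$ by (4.3). So $W$ is the whole first summand, and the extension of $\sigma|_\Gamma$ constructed above is $\sigma$ itself. By (4.4),
$$\operatorname{Hom}_\Gamma(\sigma,\sigma')=\operatorname{Hom}_G(\sigma,\sigma')\qquad(\sigma,\sigma'\in\mathcal U).$$
Thus restriction is a well-defined injection $\mathcal U\to\mathcal U_\Gamma$.

*Surjectivity.* If $\pi\in\mathcal U_\Gamma$, then $H_c\neq0$. So $\pi=\sigma|_\Gamma$ for an irreducible $\sigma$. By (4.1) and (4.5), $\sigma\in\mathcal U$.

*Topology.* Restriction preserves weak containment, so it is continuous. Conversely, let $\sigma\in\mathcal U$ and $\mathcal T\subset\mathcal U$, and put $\theta=\bigoplus_{\sigma'\in\mathcal T}\sigma'$. Suppose $\sigma|_\Gamma\prec\theta|_\Gamma$. Inducing gives
$$\sigma\prec\theta\oplus(L^2_0(X)\otimes\theta).$$
Being irreducible, $\sigma$ is weakly contained in one of these two summands. The second is excluded by (4.1). So $\sigma\prec\theta$, and the inverse map is continuous.

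Finally, suppose $\pi\in\widehat\Gamma$ has almost invariant vectors. Then $1\in\overline{\{\pi\}}$, so $\pi\in\mathcal U_\Gamma$. The corresponding $\sigma\in\mathcal U$ satisfies $1\in\overline{\{\sigma\}}$. By (F2), $\sigma$ is trivial, and so is $\pi$. ∎

## 5. Proof of Theorem E

**Lemma 5.1.** $H^1(G,W^\perp)=0$.

*Proof.* Let $U$ be the closed span of $G_1(E_1\cap W^\perp)$. It is $G$-invariant. The projection onto $E_2$ kills $E_1\cap W^\perp$ and commutes with $G_1$, so it kills $U$. Thus $\|A_2\|_U\le\lambda$. Also $\|A_1\|_{W^\perp\ominus U}\le\lambda$.

It therefore suffices to find a fixed point for a continuous affine isometric action whose linear part lies in $W^\perp$ and has $\|A_i\|\le\lambda$ for some $i$. Averaging the action over $\mu_i$ gives a strict contraction. Its unique fixed point $p$ is fixed by the commuting group $G'=\prod_{j\ne i}G_j$. By (4.3), $p$ is the only $G'$-fixed point. So $G_i$ fixes it too. ∎

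**Degree one.** We use Shalom's theorem that $\Gamma$ is square-integrable [Sh, §§2–3]. It provides a fundamental domain $D$ with the following property. For any affine isometric action $\alpha$ of $\Gamma$ with linear part $\pi$, left translation defines a continuous affine isometric action of $G$ on
$$\mathcal V=\Big\{F:G\to H\ \Big|\ F(x\gamma)=\alpha(\gamma)^{-1}F(x),\ \int_D\|F\|^2<\infty\Big\},$$
with linear part $V$.

By Lemma 5.1, there is $F\in\mathcal V$ such that the continuous cocycle $\beta(g)=gF-F$ takes values in $W$. Put $\Phi(x)=J\beta(x^{-1})$. For every $g$ and almost every $x$, the cocycle identity and (3.1) give
$$\Phi(g^{-1}x)-\Phi(x)=J\big(x^{-1}\beta(g)\big)=F(g^{-1}x)-F(x).$$
Hence $F-\Phi$ is almost everywhere equal to a constant $\xi\in H$.

The continuous function $\xi+\Phi$ then satisfies the equivariance relation everywhere. Evaluating at $e$ and $\gamma^{-1}$ gives
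$$\alpha(\gamma)\xi=\xi+J\beta(\gamma).$$
So $\xi+H_c$ is invariant, and $\alpha$ extends to $G$ on it through the cocycle $J\beta$. This proves surjectivity.

For injectivity, consider a continuous affine isometric action of $G$ on $H_c$ with a $\Gamma$-fixed point. The orbit of that point carries a $G$-invariant probability measure. A ball of measure greater than $1/2$ meets all its translates. So the orbits are bounded, and $G$ has a fixed point.

**Higher degrees.** Let $\Gamma$ be cocompact and $q<\operatorname{rank}G$. Shapiro's lemma [Bl] gives
$$H^q(\Gamma,H)\cong H^q(G,V)=H^q(G,W)\oplus H^q(G,W^\perp).$$
On the first summand, the isomorphism is restriction followed by evaluation at $e$, which is the map in the theorem. It remains to show $H^q(G,W^\perp)=0$. We use two known facts; neither is affected by finite central isogenies.

- [BGGS, §1] If $U$ is unitary and $H^q(G,U)\ne0$, then either $U$ contains an irreducible $\theta$ with $H^q(G,\theta)\neq0$, or $U$ weakly contains an irreducible $\theta$ with $H^{q-1}(G,\theta)\ne0$.
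- [BW, Chs. V, X–XII] If $\theta$ is irreducible unitary and $H^m(G,\theta)\ne0$, then the factors acting trivially in $\theta$ have total rank at least $\operatorname{rank}G-m$. This is the Künneth formula combined with vanishing below the rank.

Take $U=W^\perp$. In the first alternative, some factor acts trivially in $\theta$, contrary to (4.3).

In the second alternative, the factors acting trivially have total rank at least $2$. If there are two such factors, then $\|A_iA_j\|_{W^\perp}=1$ for some $i\ne j$. If there is only one, it has property (T), so it fixes a nonzero vector of $W^\perp$. Both conclusions contradict (4.3). ∎

## 6. Proof of Theorem C

**Finite von Neumann algebras.** Suppose $\pi(\Gamma)''$ is finite and $H_c\neq 0$. By Theorem A(1), $\sigma(G)''$ is finite. Let $\mathrm{tr}$ be a faithful normal tracial state on it.

Each $G_i$ is generated by unipotent elements $u$ for which there is $a\in G_i$ with $a^nua^{-n}\to e$. For such $u$,
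$$\mathrm{tr}\,\sigma(u)=\lim_n\mathrm{tr}\,\sigma(a^nua^{-n})=1,$$
so $\sigma(u)=1$. Thus $\sigma$ is trivial, and $H_c\subset H^\Gamma$.

Applying this to $(H^\Gamma)^\perp$ shows that $(H^\Gamma)^\perp$ is gapped. By Lemma 4.1, this proves the first case of (1).

**Characters.** Let $\varphi\ne\delta_e$ be an extremal character. Its GNS representation $\pi$ generates a finite factor $M$. Since $G$ has trivial centre, $\Gamma$ is an $S$-arithmetic group of product type with trivial amenable radical. The charmenability theorem [BBHP, Theorem A] says that an extremal character of such a group is either supported on the amenable radical or generates an amenable factor.

So $M$ is amenable and has a hypertrace. By [Be1], $\pi\otimes\bar\pi$ has almost invariant vectors. This representation generates a subalgebra of the finite algebra $M\bar\otimes\overline M$. By the previous step, it has a nonzero invariant vector. Hence $\pi$ has a nonzero finite-dimensional subrepresentation. Since $M$ is a factor, it is a matrix algebra. This proves (2).

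**Permutation representations.** It suffices to treat one orbit $Y=\Gamma/\Lambda$, and finite orbits were covered above. Let $Y$ be infinite and $H=\ell^2(Y)$, so that $V=L^2(G/\Lambda)$. If $H_c=0$, then $\pi$ is gapped.

Suppose $H_c\ne0$. Decompose $H_c=\bigoplus_IH_I$, where $G_i$ acts trivially on $H_I$ for $i\notin I$ and has no invariant vectors in $H_I$ for $i\in I$. Choose $I$ with $H_I\ne0$. Since $H^\Gamma=0$, the set $I$ is nonempty.

The projection of the cyclic vector $\delta_\Lambda$ to $H_I$ is nonzero and $\Lambda$-invariant. By (F1), $\Lambda$ has relatively compact image in $G_I$. For $i\in I$, the representation $V|_{G_i}$ is therefore induced from a compact subgroup. So it is contained in a multiple of the regular representation.

By (4.1) and Fell's absorption principle, $\|A_i\|\le\sqrt\rho<\lambda$ on the regular representation. Thus
$$E_i=0\qquad\text{for all }i\in I.\tag{6.1}$$
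So $\pi$ is gapped in this case too. This completes (1).

**Cube complexes.** Let $G$ be a real Lie group. We show that the case $H_c\neq0$ just considered cannot occur.

If $I=\{1,\dots,r\}$, then (6.1) gives $W=0$, a contradiction. Otherwise $\Gamma$ has dense image in the connected group $G_I$. Take $0\ne\xi\in H_I$, and let $Y_0\subset Y$ be the finite set on which $|\xi|$ is maximal. Every $\gamma$ whose image in $G_I$ is close enough to $e$ moves $\xi$ very little, and so preserves $Y_0$. By density and connectedness, these elements generate $\Gamma$. So $Y_0$ is invariant, which is impossible in an infinite orbit.

By (4.4) and the case of finite orbits, $G$ therefore acts trivially on $\ell^2(Y)_c$ for every countable $\Gamma$-set $Y$. Since $G$ is perfect, Theorem E gives $H^1(\Gamma,\ell^2(Y))=0$.

Now let $\Gamma$ act on a CAT(0) cube complex, and let $\mathfrak h_x$ be the set of half-spaces containing a vertex $x$. The cocycle $\gamma\mapsto1_{\mathfrak h_{\gamma x}}-1_{\mathfrak h_x}$ is supported on a countable invariant set of half-spaces. Its squared $\ell^2$-norm is $2d(x,\gamma x)$. It is a coboundary, so the orbit of $x$ is bounded. This proves (3). ∎

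## 7. Two factors are needed

If no nonzero subrepresentation of $\pi$ extends to $G$, then by (4.3) every *pair* of factors has a spectral gap on $\operatorname{Ind}\pi$. For finite-dimensional $\pi$, Theorem D gives a gap for every single factor. One might hope for this in general (compare [BS2, Conjecture 106]), but it fails.

Let $\Gamma=\mathrm{PSL}_2(\mathbb Z[1/p])$ in $G_1\times G_2=\mathrm{PSL}_2(\mathbb R)\times\mathrm{PSL}_2(\mathbb Q_p)$. Let $\Lambda$ be a free subgroup of finite index in $\mathrm{PSL}_2(\mathbb Z)$. Its closure $K$ in $G_2$ is compact and open. Choose homomorphisms $\chi_n:\Lambda\to\mathrm U(1)$ of infinite order with $\chi_n\to1$, and put
$$\pi=\bigoplus_n\operatorname{Ind}_\Lambda^\Gamma\chi_n.$$

The left $K$-invariant elements of $\operatorname{Ind}_\Lambda^G\chi_n$ supported on $G_1\times K$ form a copy of $\operatorname{Ind}_\Lambda^{G_1}\chi_n$. So $G_1$ has almost invariant vectors in $\operatorname{Ind}_\Gamma^G\pi$.

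Suppose a nonzero subrepresentation of $\pi$ extends to $G$. Since $\pi$ is generated by $\chi_n$-eigenvectors of $\Lambda$, this subrepresentation contains such an eigenvector $\xi\neq0$ for some $n$. The group $\Lambda$ is unbounded in $G_1$ and bounded in $G_2$, so (F1) forces $\xi$ to be $G_1$-invariant. Then $\chi_n$ extends continuously to the profinite group $K$, and so has finite order. This is a contradiction.
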